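\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,lmodern}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{KPZ exponents and stationary solutions for the stochastic Burgers equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic Burgers equation on $\R$ with white-in-time, spatially smooth Gaussian forcing of fixed strength and correlation length. Dunlap, Graham, and Ryzhik constructed one spacetime-stationary law for each mean. We show that every invariant measure is a mixture of these laws, assuming neither spatial homogeneity nor finite moments. For the usual mollifiers, we also establish the KPZ exponents. Solutions started from integrable perturbations of periodic data approach stationarity at the rate $t^{-1/3+o(1)}$ and no faster, stationary height increments have variance $|x|^{1+o(1)}$, and the height started from flat data has variance $t^{2/3+o(1)}$.
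\end{abstract}

\section{Introduction}

\subsection*{The equation and its known stationary solutions}

This paper concerns the long-time behavior of the stochastic Burgers equation
\begin{equation}\label{eq:SBE}
du=\tfrac12\big[\partial_x^2u-\partial_x(u^2)\big]dt+d(\partial_xV),\qquad V=\rho*W,\qquad x\in\R .
\end{equation}
Here $W$ is a cylindrical Wiener process on $L^2(\R)$, and $\rho$ is a fixed mollifier of arbitrary size. By this we mean an even function that lies in $L^1(\R)$ and in every $H^k(\R)$, with $\int\rho\ne0$. We write $R=\rho*\rho$. The solution is the gradient of a solution to the KPZ equation \cite{KPZ86}
\begin{equation}\label{eq:KPZ}
dh=\tfrac12\big[\partial_x^2h-(\partial_xh)^2+R(0)\big]dt+dV .
\end{equation}

Fix $m\in[1/2,1)$. Let $\cX_m$ be the Fr\'echet space of continuous $v$ for which the norms $\sup_x(1+|x|)^{-\ell}|v(x)|$, $\ell>m$, are finite. A probability measure on $\cX_m^N$ is \emph{invariant} if it is preserved when all $N$ components evolve by \eqref{eq:SBE} with the same noise, taken independent of the initial data. We use the following results of Dunlap, Graham, and Ryzhik \cite[Theorems 1.1, 1.2, and 1.5]{DGR21}.
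\begin{enumerate}[label=(D\arabic*),leftmargin=1.5cm]
\item\label{D1} Equation \eqref{eq:SBE} is well posed in $\cX_m$, and its solution map is almost surely continuous.
\item\label{D2} For each $\mathbf a\in\R^N$, the set of invariant measures that are also translation-invariant has a unique extreme point $\nu_{\mathbf a}$ with mean $\mathbf a$ and finite second moment. For $N=1$, the law $\nu_a$ is obtained from $\nu_0$ by adding $a$. Every translation-invariant component of $\nu_a$ has mean $a$, so Birkhoff's theorem shows that $\nu_a$-almost surely
\begin{equation}\label{eq:slope}
\lim_{|x|\to\infty}\frac1x\int_0^xv(y)\,dy=a .
\end{equation}
\item\label{D3} Solutions started from decaying perturbations of bounded periodic functions of mean $\mathbf a$ converge in law to $\nu_{\mathbf a}$ in $\cX_m^N$. We need this only for constant initial data.
\end{enumerate}

\subsection*{Classification, rate of convergence, and fluctuations}

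Our first result removes both the spatial invariance and the moment condition from the uniqueness statement in \ref{D2}.

\begin{thm}\label{thm:class}
A probability measure on $\cX_m^N$ is invariant if and only if it equals $\int\nu_{\mathbf a}\,\kappa(d\mathbf a)$ for a probability measure $\kappa$ on $\R^N$, which is then unique. In particular, the extremal invariant measures are exactly the $\nu_{\mathbf a}$.
\end{thm}

The quantitative results involve two conditions on the covariance.
\begin{enumerate}[label=(H\arabic*),leftmargin=1.5cm]
\item\label{H1} For some $\beta\in(1,\infty]$, we have $|R'(x)|\le Ce^{-c|x|^\beta}$. The case $\beta=\infty$ means that $R$ has compact support.
\item\label{H2} The function $R$ is nonincreasing on $[0,\infty)$.
\end{enumerate}
Both hold for the standard bump function and for the Gaussian, with any amplitude and width. For $t\ge16$, set
\[
\Lambda(t)=\exp\big\{(\log\log t)^{\beta/(\beta-1)}\big\}.
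\]
Thus $\Lambda(t)=t^{o(1)}$, and $\Lambda(t)=\log t$ for compactly supported mollifiers. The next theorem determines the exponent of the convergence in \ref{D3}.

\begin{thm}\label{thm:rate}
Assume \ref{H1}. Suppose that $a\in\R$, $B<\infty$, and $v\in\cX_m$ satisfy
\begin{equation}\label{eq:data}
\Big|\int_x^y(v-a)\Big|\le B\big(1+|x-y|^{1/2}\big)\qquad\text{for all }x,y\in\R .
\end{equation}
Let $u$ and $u_a$ solve \eqref{eq:SBE} with the same noise, where $u(0,\cdot)=v$ and $u_a(0,\cdot)\sim\nu_a$ is independent of the noise. There is a $C=C(\rho)$ such that, for all large $t$,
\begin{equation}\label{eq:rateup}
\sup_{x\in\R}\E|u(t,x)-u_a(t,x)|\le t^{-1/3}\Lambda(t)^C .
\end{equation}
If \ref{H2} also holds, then for all large $t$ and every coupling of $u(t,\cdot)$ with $w\sim\nu_a$,
\begin{equation}\label{eq:ratelow}
\sup_{x\in\R}\E|u(t,x)-w(x)|\ge t^{-1/3}\Lambda(t)^{-C}.
\end{equation}
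\end{thm}

Condition \eqref{eq:data} holds, for example, if $v$ is the sum of a bounded periodic function of mean $a$ and an element of $L^1(\R)+L^2(\R)$. The same analysis yields the KPZ exponents.

\begin{thm}\label{thm:fluct}
Assume \ref{H1} and \ref{H2}. Let $v\sim\nu_a$, and let $h$ solve \eqref{eq:KPZ} with $h(0,\cdot)=0$. There are $c,C>0$, depending only on $\rho$, such that for all $x,t\ge C$,
\begin{gather}
cx\le\Var\int_0^xv(y)\,dy\le x\Lambda(x)^C,\label{eq:stat}\\
\Lambda(t)^{-C}\le\frac{\Var[h(t,x)-h(t,0)]}{\min\{x,t^{2/3}\}}\le\Lambda(t)^C,\qquad
\Lambda(t)^{-C}\le\frac{\Var h(t,0)}{t^{2/3}}\le\Lambda(t)^C.\label{eq:flat}
\end{gather}
The upper bounds do not require \ref{H2}.
\end{thm}

One expects that $\Lambda$ can be replaced by a constant and that $\nu_0$ rescales to white noise; see \cite{BK18} and the introduction of \cite{DGR21}. We do not prove either statement.

Stationary solutions on the line and their basins of attraction were obtained in \cite{BCK14,BL19} for Poisson and kick forcing. Recently, Li \cite{Li26} proved a one force--one solution principle and a basin of attraction theorem for white-in-time smooth forcing. We claim no novelty for qualitative convergence. For spacetime white noise, the analogue of Theorem~\ref{thm:class} is due to Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS22} and Dunlap and Sorensen \cite{DS24}. The latter rule out stationary shocks using an explicit formula for jointly stationary solutions, which is not available for \eqref{eq:SBE}. Shocks for \eqref{eq:SBE} can be stationary in their own moving frame \cite{DR21}.

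For spacetime white noise, the exponents go back to \cite{BQS11}; see also \cite{GK22}. Those proofs rely on the invariance of Brownian motion. When the noise is smooth, the stationary law is not explicit, and to our knowledge the exponents were not known for any fixed mollifier. The Gaussian Poincar\'e inequality gives $\Var h(t,0)\le R(0)t$, and in related polymer models the exponent $2/3$ had been bounded below by $3/5$ and above by $3/4$ \cite{BTV08,Mej04}.

\subsection*{Integration by parts and close encounters of polymers}

We start from two ideas of Gu and Quastel \cite{GQ24}. First, Gaussian integration by parts expresses the variance of a height increment through $\int R'(X_s-X_s')\,ds$, where $X$ and $X'$ are polymers in the same environment. Second, the paths are exchangeable after their first meeting, so only the time before it contributes. Gu and Quastel let $R$ tend to a delta function at a fixed time and recover the invariance of white noise. Related identities for solvable models appear in \cite{GQX26,RSZZ26,Zha26}.

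We keep $R$ fixed and let time grow. The main new estimate, Proposition~\ref{prop:enc}, shows that two polymers spend only a polylogarithmic time near each other before they first meet. Its proof uses an approximate form of the Brownian resampling of \cite{CH14}: replacing the paths by Brownian bridges for a time $T$ costs a factor $e^{CT}$. Nearby bridges have a good chance of crossing unless they bend sharply away from each other. A sharp bend must be visible at some dyadic scale, and at that scale its Gaussian cost exceeds the cost of resampling.

This gives diffusive height increments. The other exponents then come from the balance $L^2/t\approx L^{1/2}$ of \cite{HHF85}, together with a dyadic comparison in the spirit of \cite{New95}.

\subsection*{Excluding stationary shocks}

Near a shock, the polymer gives comparable weights to two different velocities. In one space dimension, a Cameron--Martin shift of arbitrarily small norm can favor one of these velocities by an amount of order one. Comparable weights are therefore unlikely at large times, whatever the initial condition. Similar logarithmically spread perturbations are used in \cite{Cha19} to bound fluctuations from below.

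\subsection*{Organization of the paper}

Section~\ref{sec:poly} sets up the polymer representation, and Section~\ref{sec:enc} estimates close encounters. The upper bound in Theorem~\ref{thm:rate} is proved in Section~\ref{sec:rate}. The lower bound and Theorem~\ref{thm:fluct} are proved in Section~\ref{sec:fluct}, and Theorem~\ref{thm:class} in Section~\ref{sec:class}. Appendix~\ref{app} contains two elementary lemmas.

Constants $c$ and $C$ depend only on $\rho$ and may change from line to line. We use without comment that $\Lambda(t)\ge\log t>e$, that $\Lambda(t^2)\le\Lambda(t)^C$, and that $\Lambda(\lambda t)\le C_\eps\lambda^\eps\Lambda(t)$ for $\lambda\ge1$ and $\eps>0$.

\section{The polymer representation}\label{sec:poly}

In this section, we express solutions in terms of directed polymers. We then record the three tools used below: switching, integration by parts, and resampling.

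\subsection{Partition functions and polymer measures}

Let $\xi$ be a white noise on $(0,\infty)\times\R$. For a continuous path $X$ and a time interval $I$, put $\rho_X(s,z)=\rho(X_s-z)$ and $H_I(X)=\xi(\one_I\rho_X)$. This is a centered Gaussian variable of variance $R(0)|I|$. Let $G_t$ be the centered Gaussian density of variance $t$, and let $\mathrm E$ denote the average over a Brownian path. Define
\begin{align*}
F_{s,t}(x)&=\log\mathrm E\,e^{H_{[s,t]}(X)},&&X\text{ a Brownian motion from }(s,x),\\
f_{s,t}(x,y)&=\log\mathrm E\,e^{H_{[s,t]}(X)},&&X\text{ a Brownian bridge from }(s,x)\text{ to }(t,y).
\end{align*}
The kernels $Z_{s,t}(x,y)=G_{t-s}(x-y)e^{f_{s,t}(x,y)}$ satisfy the Chapman--Kolmogorov equation. We omit the index $s$ when it is zero.

The law of white noise is preserved by translations, shears, and time reversal. Hence $F_{s,t}$ and $f_{s,t}$ are stationary fields on $\R$ and $\R^2$, their laws depend only on $t-s$, and the law of $f_{s,t}$ is symmetric in its two arguments. To differentiate them, write $X$ as a fixed Brownian path plus an affine function. Each derivative of $e^H$ is then $e^H$ times a polynomial in Gaussian variables. Moreover, $\mathrm Ee^H\ge e^{\mathrm EH}$. It follows from Sobolev embedding that $F$ and $f$ are smooth, and that $e^{\pm F}$, $e^{\pm f}$, and their derivatives have all moments and grow at most polynomially. This justifies the differentiations and integrations by parts below.

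For $v\in\cX_m$, set $h_v(y)=\int_0^yv$ and
\begin{equation}\label{eq:CH}
\phi_t^v(x)=\int Z_t(x,y)e^{-h_v(y)}\,dy,\qquad u_t^v=-\partial_x\log\phi_t^v .
\end{equation}
We write $u_t^a$ when $v\equiv a$. If we fix $t$ and take $\xi(s,\cdot)=-\dot W(t-s,\cdot)$, then $u_t^v$ is the solution to \eqref{eq:SBE} at time $t$ with initial condition $v$. For $v\in C_c^\infty$, this is the Cole--Hopf transform combined with the Feynman--Kac formula \cite{BC95}. It extends to $\cX_m$ by density, using \ref{D1} for the solution and dominated convergence in \eqref{eq:CH}. In the same way, the flat solution to \eqref{eq:KPZ} is $R(0)t/2-F_t$.

The \emph{polymer of length $t$ from $x$ with data $v$} has density proportional to $e^{H_{[0,t]}(X)-h_v(X_t)}$ with respect to Brownian motion from $x$. It is \emph{free} if $v=0$. The polymer \emph{pinned at $y$} has density proportional to $e^{H_{[0,t]}(X)}$ with respect to the bridge from $(0,x)$ to $(t,y)$. We write $\langle\cdot\rangle$ for the polymer average given $\xi$. We also write $\bE=\E\langle\cdot\rangle$, with corresponding probability $\bP$ and norms $\|\cdot\|_p$.

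Let $U_t(x,y)=-\partial_x\log Z_t(x,y)$. Differentiation gives
\begin{equation}\label{eq:avg}
u_t^v(x)=\langle U_t(x,X_t)\rangle,\qquad U_{t'}(x,y)=\langle U_t(x,X_t)\rangle\quad(t'>t).
\end{equation}
The first average is over the polymer from $x$ with data $v$, and the second is over the polymer of length $t'$ from $x$ pinned at $y$. For $t\ge1$, we have
\begin{equation}\label{eq:U}
\E U_t(x,y)=\frac{x-y}t,\qquad\|U_t(x,y)-\E U_t(x,y)\|_2\le Ct .
\end{equation}
The identity follows from the stationarity of $f_t$. For the bound, note that $\partial_xf_t=\langle\partial_xH\rangle$, so Jensen's inequality gives $\E e^{|\partial_xf_t|}\le\mathrm E\,\E\, e^{|\partial_xH|+H-\mathrm EH}\le2e^{Ct}$.

\subsection{Two polymers in the same environment}

By a \emph{pair} we mean two polymers $X,X'$ of the same length, started from $x>x'$ and independent given $\xi$, which are either both free or both pinned at the same point. We write
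\[
D=X-X',\qquad\tau=\inf\{s:D_s=0\},\qquad\inf\emptyset=\infty .
\]
The first lemma is the argument of Karlin and McGregor \cite{KM59}.

\begin{lem}[Switching]\label{lem:switch}
Given $\xi$, the law of a pair is unchanged if the paths are exchanged after $\tau$. For $y>y'$ and $s$ less than the length, the conditional probability of $\{\tau\le s\}$ given $\xi$ and $(X_s,X_s')=(y,y')$ is
\begin{equation}\label{eq:KM}
\frac{Z_s(x,y')Z_s(x',y)}{Z_s(x,y)Z_s(x',y')}=\exp\Big\{-\int_{x'}^x[U_s(z,y')-U_s(z,y)]\,dz\Big\}.
\end{equation}
Consequently, $U_s(x,y)$ is nonincreasing in $y$, and the position of a pinned polymer at any fixed time is stochastically nondecreasing in its terminal point.
\end{lem}

\begin{proof}
The exchange preserves the Brownian reference law, by the strong Markov property, and it preserves $H(X)+H(X')$. Thus the density of $(X_s,X_s')$ at $(y,y')$ on the event $\{\tau\le s\}$ equals its density at $(y',y)$, where a meeting is forced. This proves \eqref{eq:KM}. The ratio is therefore at most $1$, everywhere by continuity, and the same holds for each kernel $Z_{s,t}$. Both monotonicity statements follow.
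\end{proof}

The next identity combines the two ideas from \cite{GQ24} described in the introduction. For free polymers of length $t$, put $g=F_t$ and $\gamma\equiv1$. For polymers pinned at $y$, put $g=f_t(\cdot,y)$ and $\gamma(s)=1-s/t$. For the pair started from $x>x'$, define
\begin{equation}\label{eq:K}
K(x,x')=-\Big\langle\int_0^{\tau\wedge t}\gamma(s)R'(D_s)\,ds\Big\rangle .
\end{equation}

\begin{lem}[Integration by parts]\label{lem:ibp}
If $x>x'$, $Y=g(x)-g(x')$, and $p\ge2$ is even, then
\[
\E Y^p=(p-1)\,\E\Big[Y^{p-2}\int_{x'}^x[K(x,z)+K(z,x')]\,dz\Big].
\]
\end{lem}

\begin{proof}
Let $X$ start from $z$, and put $\alpha_X(s,w)=\gamma(s)\rho'(X_s-w)$ for $s\le t$. Then
\[
g'(z)=\mathrm E\big[\xi(\alpha_X)e^{H(X)-g(z)}\big],\qquad
(\alpha_X,\rho_{\tilde X})_{L^2}=\int_0^t\gamma(s)R'(X_s-\tilde X_s)\,ds .
\]
Let $\mathcal K(z,w)$ be the average of the last integral over independent polymers $X$ from $z$ and $\tilde X$ from $w$. The Malliavin derivatives of $H(X)$ and $g(w)$ are $\rho_X$ and $\langle\rho_{\tilde X}\rangle$. Gaussian integration by parts in $\xi(\alpha_X)$ therefore gives
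\[
\E[g'(z)Y^{p-1}]=\E\Big[Y^{p-1}\Big(R'(0)\int_0^t\gamma-\mathcal K(z,z)\Big)+(p-1)Y^{p-2}\big(\mathcal K(z,x)-\mathcal K(z,x')\big)\Big].
\]
As $R'$ is odd, $R'(0)=\mathcal K(z,z)=0$, and Lemma~\ref{lem:switch} shows that times after the first meeting do not contribute to $\mathcal K$. Hence $\mathcal K(z,x)=K(x,z)$ and $\mathcal K(z,x')=-K(z,x')$ for $x'<z<x$. It remains to integrate in $z$.
\end{proof}

Let $\Phi\ge0$ be a deterministic functional of two paths. We write $\mathsf B_I\Phi$ for its average when both paths are replaced, on the time interval $I$, by independent Brownian bridges with the same endpoints.

\begin{lem}[Resampling]\label{lem:resample}
If $\Phi,\Psi\ge0$ and $\mathsf B_I\Phi\le\mathsf B_I\Psi$, then $\bE\Phi\le e^{9R(0)|I|}\,\bE\Psi$ for every pair whose time interval contains $I$.
\end{lem}

\begin{proof}
Let $\langle\cdot\rangle^\circ$ and $\bE^\circ$ refer to the polymers with $H_I$ removed from their weights. These paths are Brownian bridges on $I$ given the rest, so $\bE^\circ\Phi\le\bE^\circ\Psi$. The density of the original pair with respect to the modified one is
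\[
\mathcal W=\frac{e^{H_I(X)+H_I(X')}}{\langle e^{H_I}\rangle_x^\circ\,\langle e^{H_I}\rangle_{x'}^\circ}.
\]
Fix the paths and the noise outside $I$, and let $\E_I$ average over the noise in $I$, on which $\langle\cdot\rangle^\circ$ does not depend. Put $\sigma^2=R(0)|I|$. Since $\langle e^{H_I}\rangle^\circ\ge e^{\langle H_I\rangle^\circ}$, the variable $\log\mathcal W$ is bounded above by a centered Gaussian of standard deviation at most $4\sigma$. Thus $\E_I\mathcal W\le e^{8\sigma^2}$. Also, $\E_I\log\langle e^{H_I}\rangle^\circ\le\sigma^2/2$, so $\E_I\mathcal W\ge e^{\E_I\log\mathcal W}\ge e^{-\sigma^2}$. Therefore,
\[
\bE\Phi\le e^{8\sigma^2}\bE^\circ\Phi\le e^{8\sigma^2}\bE^\circ\Psi\le e^{9\sigma^2}\bE\Psi.\qedhere
\]
\end{proof}

\section{Close encounters and diffusive increments}\label{sec:enc}

In this section, we estimate $K$ from above and from below. A \emph{profile of length at most $t$} is any translate of $F_{s,s'}$, $f_{s,s'}(\cdot,y)$, or $f_{s,s'}(x,\cdot)$ with $s'-s\le t$.

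\subsection{The upper bound}

\begin{prop}\label{prop:incr}
Let $t\ge16$ and $p\ge2$, and let $g$ be a profile of length at most $t$. Then
\begin{equation}\label{eq:crude}
\|g(x)-g(x')\|_p\le Cp\,t^{1/2}|x-x'|^{1/4}.
\end{equation}
If \ref{H1} holds, then
\begin{equation}\label{eq:incr}
\|g(x)-g(x')\|_p\le p\,\Lambda(t)^C|x-x'|^{1/2}.
\end{equation}
\end{prop}

The bound \eqref{eq:incr} rests on the following estimate, which is uniform in the endpoints of the polymers.

\begin{prop}\label{prop:enc}
Let $t\ge16$ and $r,q\ge1$. For a pair of length $t'\le t$, let $N_r$ be the Lebesgue measure of $\{s<\tau\wedge t':D_s\le r\}$. Then $\|N_r\|_q\le q(\log t)^{Cr}$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:incr}]
By symmetry, we may take $g$ as in Lemma~\ref{lem:ibp}. We may also take $p$ even. That lemma and H\"older's inequality give
\begin{equation}\label{eq:holder}
\|g(x)-g(x')\|_p^2\le2p\,|x-x'|\sup_{z>z'}\|K(z,z')\|_{p/2}.
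\end{equation}
As $|K|\le Ct$, the left side is at most $Cpt|x-x'|$. It is also at most $Cpt$ by Gaussian concentration, because the Malliavin derivative of $g(x)$ has squared norm at most $R(0)t$. The geometric mean of these bounds gives \eqref{eq:crude}.

Under \ref{H1}, Proposition~\ref{prop:enc} yields
\[
\|K\|_{p/2}\le\sum_{r=1}^\infty\sup_{[r-1,r]}|R'|\;\|N_r\|_{p/2}\le p\sum_{r=1}^\infty\sup_{[r-1,r]}|R'|\;e^{Cr\log\log t}\le p\,\Lambda(t)^C .
\]
The last sum has finitely many terms if $\beta=\infty$, and otherwise we used Young's inequality. Now \eqref{eq:incr} follows from \eqref{eq:holder}.
\end{proof}

To prove Proposition~\ref{prop:enc}, we compare a close encounter with a crossing. Let $n$ be the least integer with $2^n\ge\log t$, and put $T=2^nr$.

\begin{lem}\label{lem:key}
In the setting of Proposition~\ref{prop:enc}, let $T\le s\le t'-T$, and let $\Phi\ge0$ depend only on the paths up to time $s-T$. Then
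\[
\bE[\Phi;\,0<D_s\le r]\le(\log t)^{Cr}\,\bE[\Phi;\,D_s\le0]+t^{-1}\bE\Phi .
\]
\end{lem}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:enc}]
Write $N=N_r$, and let $N(s)$ be the part of $N$ accumulated by time $s$. Then
\[
N^q=q\int_0^{t'}N(s)^{q-1}\one\{s<\tau,\ D_s\le r\}\,ds .
\]
Times outside $[T,t'-T]$ contribute at most $2TN^{q-1}$ to the integral. For the other times, apply Lemma~\ref{lem:key} with $\Phi=(N(s-T)+T)^{q-1}\one\{\tau>s-T\}$. Since $D_s\le0$ implies $\tau\le s$, the expectation of the integrand is at most
\[
(\log t)^{Cr}\,\bE\big[(N+T)^{q-1};\,s-T<\tau\le s\big]+t^{-1}\bE(N+T)^{q-1}.
\]
The set of $s$ with $s-T<\tau\le s$ has measure at most $T\le2r\log t$. After increasing $C$, we obtain
\[
\|N\|_q^q\le q(\log t)^{Cr}(\|N\|_q+T)^{q-1}.
\]
Either $\|N\|_q\le qT$, or the last factor is at most $e\|N\|_q^{q-1}$. The claim follows in both cases.
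\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Fix $A\ge2$ with $A^2/8\ge18R(0)+1$. For $0\le k\le n$ and $0\le w\le T$, define
\[
T_k=2^kr,\qquad a_k=A(n+1-k),\qquad I_k=[s-T_k,s+T_k],\qquad M(w)=\tfrac12(D_{s-w}+D_{s+w}).
\]
One of the following events must occur:
\begin{align*}
E_0&=\{M(T_0)\le a_0T_0\},\\
E_k&=\{M(T_k)\le a_kT_k,\ M(T_{k-1})>a_{k-1}T_{k-1}\},\qquad1\le k\le n,\\
E_*&=\{M(T_n)>AT_n\}.
\end{align*}

We treat $E_k$ by resampling on $I_k$. Under $\mathsf B_{I_k}$, the difference $D$ is a Brownian bridge with variance parameter $2$. A covariance computation shows that $w\mapsto M(T_k-w)$ is then a standard Brownian motion on $[0,T_k]$. It starts at $d=M(T_k)$ and ends at $D_s$. If $d\le a_kT_k$ and $0<z\le r$, then
\[
\frac{G_{T_k}(z-d)}{G_{T_k}(z-r-d)}=\exp\frac{r^2+2r(d-z)}{2T_k}\le e^{r/2+ra_0}=:\Theta .
\]
For such $d$, therefore,
\begin{equation}\label{eq:shift}
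\mathsf B_{I_k}\one\{0<D_s\le r\}\le\Theta\,\mathsf B_{I_k}\one\{D_s\le0\}.
\end{equation}

If $k\ge1$, condition further on $D_s=z\in(0,r]$. Then $M(T_{k-1})$ is Gaussian with variance $T_k/4$ and mean at most $(a_kT_k+r)/2$. On $E_k$, it exceeds its mean by at least $(AT_k-r)/2\ge AT_k/4$. This has probability at most $e^{-A^2T_k/8}$. As resampling does not change $\Phi$, we deduce from \eqref{eq:shift} that
\[
\mathsf B_{I_k}\big[\Phi\one_{E_k}\one\{0<D_s\le r\}\big]\le e^{-A^2T_k/8}\,\Theta\,\mathsf B_{I_k}\big[\Phi\one\{D_s\le0\}\big].
\]
For $k=0$, the same bound holds without the exponential factor. On $E_*$, the Brownian motion must fall by at least $AT/2$ to end below $r$, so
\[
\mathsf B_{I_n}\big[\Phi\one_{E_*}\one\{D_s\le r\}\big]\le e^{-A^2T/8}\,\mathsf B_{I_n}\Phi .
\]

Apply Lemma~\ref{lem:resample} to each of these inequalities and add them. By the choice of $A$,
\[
\bE[\Phi;\,0<D_s\le r]\le\Theta\Big(e^{18R(0)r}+\sum_{k=1}^ne^{-T_k}\Big)\bE[\Phi;\,D_s\le0]+e^{-T}\bE\Phi .
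\]
This proves the lemma, since $a_0\le C\log\log t$ and $T\ge\log t$.
\end{proof}

\subsection{The lower bound}

Under \ref{H2}, we have $K\ge0$. We now show that a meeting contributes a definite amount to its mean.

\begin{prop}\label{prop:Klow}
Assume \ref{H2}. There are $c,x_0>0$ such that the free pair of length $t\ge4$, started from $x\ge x_0$ and $0$, satisfies
\[
\E K(x,0)\ge c\big[\bP(\tau\le t/2)-\tfrac12\big].
\]
\end{prop}

\begin{proof}
Fix an integer $j\in[1,t-2]$, and resample on $I=[j-1,j+2]$. Suppose that $\tau>j-1$ and $D_{j+2}>0$, so that $d_0=D_{j-1}$ and $d_1=D_{j+2}$ are both positive. Write $k_w=G_{2w}$ and $s=j-1+w$, with $w\in[1,2]$. Under the bridge law, the density of $\tau$ at $s$, and that of $D_s$ at $z>0$ on $\{\tau>s\}$, are respectively
\[
\frac{d_0}{w}\,\frac{k_w(d_0)\,k_{3-w}(d_1)}{k_3(d_0-d_1)}
\qquad\text{and}\qquad
\frac{[k_w(d_0-z)-k_w(d_0+z)]\,k_{3-w}(d_1-z)}{k_3(d_0-d_1)}.
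\]
The bracket equals $2k_w(d_0)e^{-z^2/4w}\sinh(d_0z/2w)$, and $k_{3-w}(d_1-z)\ge e^{-z^2/4}k_{3-w}(d_1)$. Hence the second density is at least $ze^{-z^2/2}$ times the first. With $c_0=\int_0^\infty|R'(z)|ze^{-z^2/2}\,dz>0$, Lemma~\ref{lem:resample} gives
\[
e^{27R(0)}\,\bE\int_j^{j+1}|R'(D_s)|\one\{s<\tau\}\,ds\ge c_0\,\bP(\tau\in[j,j+1],\,D_{j+2}>0)=\frac{c_0}2\,\bP(\tau\in[j,j+1]).
\]
The equality is by switching. Summing over $j$, we find $\E K(x,0)\ge c\,\bP(1\le\tau\le t/2)$.

If $D_2>0$, the bridge on $[0,2]$ has mean at least $x/2$ on $[0,1]$. Switching and resampling thus give $\bP(\tau\le1)=2\bP(\tau\le1,\,D_2>0)\le Ce^{-x^2/8}$, which is at most $1/2$ for large $x$.
\end{proof}

\section{Convergence to the stationary solutions}\label{sec:rate}

In this section, we use the increment bounds to locate the polymer, and then use the monotonicity of $U_t$ to compare solutions. For $t\ge16$, set
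\[
q=8+\log t,\qquad L_t=\begin{cases}t^{2/3}\Lambda(t)^{C_1}&\text{if \ref{H1} holds},\\ C_1t^{7/8}&\text{otherwise},\end{cases}
\]
where $C_1$ is a large constant. In both cases $L_t=o(t^{9/10})$, and
\begin{equation}\label{eq:sum}
\sup_{t'\ge t}\frac{L_{t'}}{t'}+\sum_{k\ge0}\frac{L_{2^kt}}{2^kt}\le\frac{CL_t}t .
\end{equation}
We say that $v$ is \emph{$(a,L)$-regular at $(t,x)$} if $L\ge L_t$ and
\[
\Big|\int_{x-at}^{x-at+y}(v-a)\Big|\le\frac Lt\,(L+|y|)\qquad\text{for all }y\in\R .
\]

\begin{prop}\label{prop:stab}
If $v\in\cX_m$ is $(a,L)$-regular at $(t,x)$, then for all $t'\ge t$,
\[
\E|u_t^v(x)-U_t(x,x-at)|+\E|u_t^v(x)-u_{t'}^a(x)|\le CL/t .
\]
\end{prop}

The proof uses two lemmas.

\begin{lem}\label{lem:loc}
Polymers started from $x$ satisfy the following bounds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For the free polymer of length $t$ and $s\le t$, we have $\|X_s-x\|_q\le CL_t$.
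\item For the polymer of length $t'$ pinned at $y$, and $s,t'-s\in[0,t]$, we have $\|X_s-x-\frac s{t'}(y-x)\|_q\le CL_t$.
\item For the polymer of length $t$ with data that are $(a,L)$-regular at $(t,x)$, we have $\|X_t-x+at\|_q\le CL$.
\end{enumerate}
\end{lem}

\begin{proof}
Define
\begin{equation}\label{eq:semi}
[g]_L=\sup_{y\in\R}\frac{|g(y)-g(0)|}{L+|y|}.
\end{equation}
Let $g$ be a profile of length at most $t$. By Proposition~\ref{prop:incr} and Lemma~\ref{lem:chain}, $\|[g]_L\|_q$ is at most $Cq\,t^{1/2}L^{-3/4}$, and under \ref{H1} it is at most $q\Lambda(t)^CL^{-1/2}$. If $C_1$ is large, it follows that $\|[g]_L\|_q\le L/t$ for all $L\ge L_t$.

Take $L=L_t$ in (a) and (b). In each of the three cases, the displacement in question has density proportional to $e^{g}G_S$ given $\xi$, for some $S\le t$. In (a) and (b), $g$ is the sum of two profiles, one from each side of time $s$. In (c), it is the sum of a profile and $y\mapsto-\int_{x-at}^{x-at+y}(v-a)$. Thus $\|[g]_L\|_q\le2L/t$. Since $\sqrt{qt}\le CL$, Lemma~\ref{lem:tilt} gives the result.
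\end{proof}

\begin{lem}\label{lem:mono}
If a polymer satisfies $\|X_t-y\|_q\le\ell$ with $\ell\ge1$, then $\bE|U_t(x,X_t)-U_t(x,y)|\le C\ell/t$.
\end{lem}

\begin{proof}
Let $\ell_k=e^62^k\ell$ and $\Delta_k=U_t(x,y-\ell_k)-U_t(x,y+\ell_k)$. By Lemma~\ref{lem:switch}, we have $|U_t(x,X_t)-U_t(x,y)|\le\Delta_k$ when $|X_t-y|\le\ell_k$. By \eqref{eq:U}, $\E\Delta_k=2\ell_k/t$ and $\|\Delta_k\|_2\le2\ell_k/t+Ct$. Markov's inequality gives $\bP(|X_t-y|>\ell_k)\le(2^kt)^{-6}$. By the Cauchy--Schwarz inequality, the expectation in the statement is at most
\[
\E\Delta_0+\sum_{k\ge0}(2^kt)^{-3}\|\Delta_{k+1}\|_2\le C\ell/t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
The first term is bounded by \eqref{eq:avg}, Lemma~\ref{lem:loc}(c), and Lemma~\ref{lem:mono}. Using Lemma~\ref{lem:loc}(b) instead, we obtain
\[
\E|U_{t'}(x,x-at')-U_t(x,x-at)|\le CL_t/t
\]
for $t\le t'\le2t$. By \eqref{eq:sum}, this extends to all $t'\ge t$. Finally, the constant $a$ is $(a,L_{t'})$-regular at $(t',x)$, so the bound on the first term gives $\E|u_{t'}^a(x)-U_{t'}(x,x-at')|\le CL_t/t$. The triangle inequality completes the proof.
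\end{proof}

\begin{proof}[Proof of \eqref{eq:rateup}]
For $L\ge1$, we have $B(1+|y|^{1/2})\le2BL^{-1/2}(L+|y|)$. Hence, for large $t$, the function $v$ is $(a,L_t)$-regular at $(t,x)$ for every $x$.

By the Chapman--Kolmogorov equation, $u_{t+S}^a=u_t^{v_S}$, where $v_S$ is independent of the noise on $[0,t]$ and has the law of $u_S^a$. By \ref{D3} and \ref{D1}, the pair $(u_t^v(x),u_{t+S}^a(x))$ converges in law to $(u(t,x),u_a(t,x))$ as $S\to\infty$. Proposition~\ref{prop:stab} and Fatou's lemma now give $\E|u(t,x)-u_a(t,x)|\le CL_t/t$.
\end{proof}

\section{Fluctuations and optimality of the rate}\label{sec:fluct}

In this section, we assume \ref{H1}, and use \ref{H2} only for lower bounds. By \ref{D2}, it suffices to prove Theorem~\ref{thm:fluct} for $a=0$. Put $Y_t(x)=\int_0^xu_t^0=F_t(0)-F_t(x)$. Lemma~\ref{lem:ibp} and stationarity give
\begin{equation}\label{eq:var}
\E Y_t(x)^2=2\int_0^x\E K(z,0)\,dz,
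\end{equation}
where $K$ refers to free polymers of length $t$.

\subsection{The stationary solution}

\begin{proof}[Proof of \eqref{eq:stat}]
Let $x\ge16$, $t_k=2^kx^{3/2}$, and $\delta_k=Y_{t_{k+1}}(x)-Y_{t_k}(x)$. Propositions~\ref{prop:stab} and \ref{prop:incr} give
\[
\|\delta_k\|_1\le2^{-k/3}x^{1/2}\Lambda(t_k)^C,\qquad\|\delta_k\|_8\le x^{1/2}\Lambda(t_k)^C .
\]
Since $\|\delta_k\|_4\le\|\delta_k\|_1^{1/7}\|\delta_k\|_8^{6/7}$, the sequence $Y_{t_k}(x)$ converges in $L^4$ to a centered limit $Y(x)$. Applying \eqref{eq:incr} to the initial term as well, we find
\begin{equation}\label{eq:four}
\|Y(x)\|_4\le x^{1/2}\Lambda(x)^C .
\end{equation}
By \ref{D3}, $Y(x)$ has the law of $\int_0^xv$ with $v\sim\nu_0$. This proves the upper bound.

For the lower bound, consider the free pair started from $z>0$ and $0$, and let $\ell=t^{9/10}$. By \eqref{eq:KM} and monotonicity,
\[
\bP(\tau>t/2)\le\bP\big(|X_{t/2}|\vee|X'_{t/2}|>\ell\big)+\E\int_0^z[U_{t/2}(w,-\ell)-U_{t/2}(w,\ell)]\,dw .
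\]
The first term tends to zero as $t\to\infty$ by Lemma~\ref{lem:loc}(a), and the second equals $4z\ell/t$. Proposition~\ref{prop:Klow} thus gives $\liminf_{t\to\infty}\E K(z,0)\ge c$ for $z\ge x_0$. As $K\ge0$, Fatou's lemma in \eqref{eq:var} yields $\E Y(x)^2\ge cx$ for $x\ge2x_0$.
\end{proof}

H\"older's inequality gives $\|Y\|_1\ge\|Y\|_2^3/\|Y\|_4^2$. Hence, by \eqref{eq:stat} and \eqref{eq:four}, there is an $x_1$ such that
\begin{equation}\label{eq:one}
\E|Y(x)|\ge x^{1/2}\Lambda(x)^{-C}\qquad\text{for }x\ge x_1 .
\end{equation}

\subsection{Flat initial data}

\begin{proof}[Proof of \eqref{eq:flat}]
In the proof of Proposition~\ref{prop:incr}, we saw that $|\E K(z,0)|\le\Lambda(t)^C$. Moreover, $D_s\ge z/2$ unless one of the paths has moved by more than $z/4$. Hence \ref{H1} and Lemma~\ref{lem:loc}(a) imply
\[
|\E K(z,0)|\le\int_0^t\bE|R'(D_s)|\,ds\le Ct\big[e^{-cz}+(CL_t/z)^q\big].
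\]
As $q=8+\log t$, the integral of the right side over $z\ge C_2L_t$ is bounded if $C_2$ is large. By \eqref{eq:var},
\begin{equation}\label{eq:flatup}
\E Y_t(x)^2\le\min\{x,t^{2/3}\}\Lambda(t)^C .
\end{equation}

Next, Proposition~\ref{prop:stab} gives $\E|Y_t(x)-Y(x)|\le xt^{-1/3}\Lambda(t)^C$. If $C_3$ is large, this and \eqref{eq:one} show that
\[
\E|Y_t(x)|\ge x^{1/2}\Lambda(t)^{-C}\qquad\text{for }x_1\le x\le t^{2/3}\Lambda(t)^{-C_3}.
\]
Under \ref{H2}, the right side of \eqref{eq:var} is nondecreasing in $x$. This gives the lower bound for larger $x$, and so proves the first part of \eqref{eq:flat}. Spatial translations of white noise are mixing, so $\E Y_t(x)^2\to2\Var F_t(0)$ as $x\to\infty$. The second part follows.
\end{proof}

\subsection{The lower bound on the rate}

On scales beyond $t^{2/3}$, the stationary height increments fluctuate more than those of the solution at time $t$. This keeps the two laws apart.

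\begin{proof}[Proof of \eqref{eq:ratelow}]
By \eqref{eq:CH} and the stationarity of $f_t$, the field $u_t^v$ has the law of $a+u_t^{v-a}(\cdot-at)$. We may therefore take $a=0$. Put $\delta=h_v(X_t)-h_v(x)$, and let $\langle\cdot\rangle^0$ and $\langle\cdot\rangle^v$ refer to the polymers from $x$ with data $0$ and $v$. Then
\[
\log\phi_t^v(x)+h_v(x)-F_t(x)=\log\langle e^{-\delta}\rangle^0=-\log\langle e^\delta\rangle^v .
\]
By Jensen's inequality, this lies between $-\langle\delta\rangle^0$ and $-\langle\delta\rangle^v$. For large $t$, its $L^1$ norm is at most $CBL_t^{1/2}$, by \eqref{eq:data} and Lemma~\ref{lem:loc}(c). Together with \eqref{eq:flatup}, this gives
\[
\E\Big|\int_0^xu_t^v-h_v(x)\Big|\le t^{1/3}\Lambda(t)^C\qquad\text{for all }x>0 .
\]
Since $Y(x)$ is centered, $\E|Y(x)-h_v(x)|\ge\frac12\E|Y(x)|$. For any coupling and $x_1\le x\le t$, it follows from \eqref{eq:one} that
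\[
x\sup_z\E|u(t,z)-w(z)|\ge x^{1/2}\Lambda(t)^{-C}-t^{1/3}\Lambda(t)^C .
\]
We conclude by choosing $x=t^{2/3}\Lambda(t)^{C_4}$ with $C_4$ large.
\end{proof}

\section{Classification of all invariant measures}\label{sec:class}

In this section, we prove Theorem~\ref{thm:class}. Neither \ref{H1} nor \ref{H2} is assumed. The main step is to show that a stationary solution has the same average at both ends of the line.

\begin{prop}\label{prop:slope}
If $\nu$ is an invariant measure on $\cX_m$, then $\nu$-almost every $v$ satisfies \eqref{eq:slope} for some $a=a(v)\in\R$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose that $v$ satisfies \eqref{eq:slope}, and fix $x\in\R$ and $\eps>0$. Then $v$ is $(a,\eps t)$-regular at $(t,x)$ for all large $t$. Proposition~\ref{prop:stab} therefore gives $\E|u_t^v(x)-u_t^a(x)|\to0$.

Now let $\nu$ be invariant on $\cX_m^N$. By Proposition~\ref{prop:slope}, applied to the marginals, $\nu$-almost every $\mathbf v$ has a vector of averages $\mathbf a(\mathbf v)$. By the previous paragraph and \ref{D3}, the finite-dimensional distributions of the solution started from $\mathbf v$ converge to those of $\nu_{\mathbf a(\mathbf v)}$. Invariance and bounded convergence give $\nu=\int\nu_{\mathbf a(\mathbf v)}\,\nu(d\mathbf v)$. Conversely, every mixture of the $\nu_{\mathbf a}$ is invariant. By \eqref{eq:slope}, the mixing measure must be the law of $\mathbf a(\mathbf v)$, so it is unique.
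\end{proof}

\subsection{The polymer selects one velocity}

For the polymer of length $t$ from $x$ with data $v$, let $\pi_{t,x}$ be the law of $-X_t/t$ given $\xi$.

\begin{lem}\label{lem:one}
If $I$ and $J$ are disjoint compact intervals of positive length, then
\[
\lim_{t\to\infty}\sup_{v\in\cX_m}\E[\pi_{t,0}(I)\,\pi_{t,0}(J)]=0 .
\]
\end{lem}

\begin{proof}
Let $I'$ be a compact interval that is disjoint from $J$ and contains $I$ in its interior. Fix $\theta\in(0,1)$, and define
\[
\psi(s,z)=\frac{\one\{\theta t\le s\le t,\ -z/s\in I'\}}{s\log(1/\theta)},\qquad\Gamma(X)=(\psi,\rho_X)_{L^2}.
\]
Then $\|\psi\|_{L^2}^2=|I'|/\log(1/\theta)$ and $|\Gamma|\le\|\rho\|_{L^1}$.

Let $\langle\cdot\rangle_I$ refer to the polymer conditioned on $-X_t/t\in I$. It is a mixture of pinned polymers. By Lemma~\ref{lem:switch}, its position at time $s$ lies stochastically between those of the polymers pinned at the two endpoints of $-tI$. By Lemma~\ref{lem:loc}(b), the probability that $X_s$ is farther than $t^{9/10}$ from $-sI$ tends to zero, uniformly in $s$ and $v$. The same holds for $J$. As $\rho\in L^1$, it follows that
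\begin{equation}\label{eq:Gamma}
\langle\Gamma\rangle_I\to\int\rho,\qquad\langle\Gamma\rangle_J\to0
\end{equation}
in mean as $t\to\infty$, uniformly in $v$.

Put $P=\pi_{t,0}(I)/\pi_{t,0}(I\cup J)$. Its Malliavin derivative in the direction $\psi$ is $P(1-P)(\langle\Gamma\rangle_I-\langle\Gamma\rangle_J)$. Integration by parts gives
\[
\big|\E\big[P(1-P)(\langle\Gamma\rangle_I-\langle\Gamma\rangle_J)\big]\big|=|\E[P\,\xi(\psi)]|\le\|\psi\|_{L^2}.
\]
Since $\pi_{t,0}(I)\pi_{t,0}(J)\le P(1-P)$, we see from \eqref{eq:Gamma} that the upper limit in the statement is at most $\|\psi\|_{L^2}/|\int\rho|$. Now let $\theta\downarrow0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:slope}}

Take $v\sim\nu$ independent of $\xi$, so that $u_t^v\sim\nu$ for all $t$. For $x<x'$, formula \eqref{eq:CH} shows that
\begin{equation}\label{eq:RN}
\frac{d\pi_{t,x}}{d\pi_{t,x'}}(b)=\exp\int_x^{x'}[U_t(z,-bt)-u_t^v(z)]\,dz,
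\end{equation}
and this is nondecreasing in $b$. By monotonicity, \eqref{eq:U}, and Proposition~\ref{prop:stab},
\begin{equation}\label{eq:replace}
\E|U_t(z,-bt)-u_t^b(z)|\le(|z|+CL_t)/t .
\end{equation}

From now on, $x$, $x'$, $b$, and $b'$ are rational. By \ref{D3}, the countable family consisting of $u_t^v$, the $u_t^b$, and the numbers $\pi_{t,x}((-\infty,b])$ is tight along integer times. Let $w$, $w^b$, and $p_x(b)$ form a joint subsequential limit in law. Then $w\sim\nu$, $w^b\sim\nu_b$, and each $p_x$ is nondecreasing. Put
\[
E_b(x,x')=\exp\int_x^{x'}(w^b-w).
\]
From \eqref{eq:RN} and \eqref{eq:replace}, we obtain almost surely, for all $x<x'$ and $b<b'$,
\begin{gather}
E_b(x,x')\,[p_{x'}(b')-p_{x'}(b)]\le p_x(b')-p_x(b)\le E_{b'}(x,x')\,[p_{x'}(b')-p_{x'}(b)],\label{eq:sand}\\
p_x(b)\le E_b(x,x+1),\qquad1-p_x(b)\le E_b(x-1,x)^{-1}.\label{eq:tails}
\end{gather}

Since $w^b-b\sim\nu_0$, the bounds \eqref{eq:tails} show that $p_x$ has limits $0$ and $1$ at $-\infty$ and $+\infty$. By Lemma~\ref{lem:one}, $p_0$ cannot increase across both of two disjoint closed rational intervals. Hence there is a finite random $a$ such that $p_0(b)=0$ for $b<a$ and $p_0(b)=1$ for $b>a$. By \eqref{eq:sand}, every $p_x$ increases across the same intervals as $p_0$, so it has the same property with the same $a$.

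For $b<a<b'$, inequality \eqref{eq:sand} now reads $E_b(x,x')\le1\le E_{b'}(x,x')$. By continuity, $w^b\le w\le w^{b'}$ on $\R$. Each $w^b$ has average $b$ by \eqref{eq:slope}. Letting $b\uparrow a$ and $b'\downarrow a$, we conclude that $w$ satisfies \eqref{eq:slope}.\qed

\appendix
\section{Two elementary lemmas}\label{app}

We prove here the two facts about the seminorm \eqref{eq:semi} that were used in Lemma~\ref{lem:loc}.

\begin{lem}\label{lem:chain}
Let $q\ge8$ and $\alpha\in\{1/4,1/2\}$. If a continuous process $g$ satisfies $\|g(y)-g(y')\|_q\le M|y-y'|^\alpha$ for all $y,y'$, then $\|[g]_L\|_q\le CML^{\alpha-1}$.
\end{lem}

\begin{proof}
Let $S(\ell)=\sup_{|y|\le\ell}|g(y)-g(0)|$. Dyadic chaining gives
\[
\|S(\ell)\|_q\le\sum_{j\ge0}2^{(j+1)/q}M(2^{-j}\ell)^\alpha\le CM\ell^\alpha .
\]
The claim follows because $[g]_L\le2\sum_{k\ge0}S(2^kL)/(2^kL)$.
\end{proof}

\begin{lem}\label{lem:tilt}
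Let $L\ge\sqrt S$ and $q\ge1$, and let $g$ be continuous with $[g]_L<\infty$. The probability measure $\mu$ with density proportional to $e^gG_S$ satisfies
\[
\Big(\int|y|^q\,\mu(dy)\Big)^{1/q}\le3L+8S[g]_L+C\sqrt{qS}.
\]
\end{lem}

\begin{proof}
We may assume that $g(0)=0$. Put $M=[g]_L$. Jensen's inequality gives $\int e^gG_S\ge e^{-2ML}$, so the density of $\mu$ is at most $e^{M(3L+|y|)}G_S(y)$. If $|y|\ge3L+8SM$, the exponent is at most $2M|y|\le y^2/4S$, and the density is at most $\sqrt2\,G_{2S}(y)$. The Gaussian moment bound finishes the proof.
\end{proof}

\end{document}
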